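\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\bf P}}
\newcommand{\CC}{{\bf C}}
\newcommand{\OO}{{\cal O}}
\newcommand{\DD}{{\cal D}}
\newcommand{\YY}{{\cal Y}}
\newcommand{\bw}{{\bf w}}
\newcommand{\bv}{{\bf v}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\trdeg}{tr.deg}
\begin{document}

\begin{center}
\Large\bf Non-rationality of singular Fano hypersurfaces\\
of higher index
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.5cm}

\begin{quote}\small
We prove a necessary condition of Noether--Fano type for rationality of a factorial Fano hypersurface $V_d\subset\PP^M$ of degree $d\geq(M+3)/2$ with arbitrary singularities. If $V$ is rational, or merely ruled, then every good embedded resolution of $V$ has an exceptional divisor $E$ with $(M-1)\ord_EV>(d-2)\,a(E)$. In particular, if $M\geq5$, the singularities of $V$ are ordinary points and $V$ is not a cone, then $V$ is rational if and only if it has a point of multiplicity $d-1$. There is no condition of general position and no bound on the number of points. A similar inequality excludes conic bundle structures. The proof shows that the number of rational curves through a general point of $V$, having prescribed contacts with any collection of divisorial valuations, is divisible by a small prime.
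\end{quote}

\noindent 0. Introduction

0.1. Ruled varieties

0.2. Good resolutions

0.3. The main result

0.4. Earlier results

\noindent 1. Start of the proof

1.1. Curves and valuations

1.2. Systems of conditions

1.3. The crucial fact

\noindent 2. Curves in the ambient space

2.1. Ambient systems

2.2. Limits on the hypersurface

2.3. Lifting a system

2.4. The induction

\noindent 3. The technique of local deformations

3.1. Patching

3.2. A product formula

3.3. Proof of Proposition 5

\section*{Introduction}

\subsection{Ruled varieties}

The ground field is $\CC$. A variety is {\it ruled} if it is birational to a product $B\times\PP^1$. It has a {\it conic bundle structure} if it admits a dominant rational map whose generic fibre is birational to a smooth conic. Rational varieties of positive dimension are ruled.

A hypersurface of degree $d$ with a point of multiplicity $d-1$ is rational, as one sees by projecting from that point. Our aim is to determine how singular a Fano hypersurface has to be in order to be rational.

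\subsection{Good resolutions}

Let
$$
V=\{F=0\}\subset\PP=\PP^M,\quad M\geq4,
$$
be a normal hypersurface of degree $d\leq M$ and index $r=M+1-d$. We say that $V$ is {\it factorial} if every prime divisor on $V$ is cut out by a form. By Grothendieck's theorems [Gr], this holds whenever $\dim{\rm Sing}\,V\leq M-5$.

\medskip
{\bf Definition 1.} A {\it good resolution} is a projective birational morphism $W\to\PP$, with $W$ smooth, such that

(i) the strict transform $Y$ of $V$ and the exceptional divisors form a divisor with simple normal crossings;

(ii) for each exceptional prime divisor $E$, the set $E\cap Y$ is irreducible or empty.
\medskip

Good resolutions exist: take a log resolution and blow up, one after another, the components of those $E\cap Y$ that are reducible. We write $a(E)$ for the discrepancy of $E$ over $\PP$, and $b(E)=\ord_EV$.

\medskip
{\bf Definition 2.} Let $p$ be a prime. The hypersurface $V$ satisfies the {\it condition} $(N_p)$ if $2d\geq M+1+p$ and there is a good resolution such that
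\begin{equation}\label{NF}
(M+1-p)\,b(E)\leq(d-p)\,a(E)
\end{equation}
for every exceptional divisor $E$ meeting $Y$.

\subsection{The main result}

{\bf Theorem.} {\it Let $V$ be factorial.

{\rm(i)} If $V$ satisfies $(N_2)$, then $V$ is not ruled. In particular, it is non-rational.

{\rm(ii)} If $V$ satisfies $(N_3)$, then $V$ has no conic bundle structure.}
\medskip

So a rational factorial Fano hypersurface of degree $d\geq(M+3)/2$ has a ``maximal singularity'' on every good resolution, that is, an exceptional divisor with
$$
b(E)>\frac{d-2}{M-1}\,a(E).
$$
Hypersurfaces with an ordinary point of multiplicity $d-1$ show that $d-2$ cannot be replaced by $d-1$. Factoriality cannot be omitted: a general determinantal quartic threefold is nodal, satisfies $(N_2)$ and is rational.

A singular point is {\it ordinary} if its projectivized tangent cone is smooth. For such singularities we get a rationality criterion.

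\medskip
{\bf Corollary 1.} {\it Let $M\geq5$ and $(M+3)/2\leq d\leq M$. Assume that $V$ has only ordinary singular points and is not a cone. Then the following are equivalent:

{\rm(a)} $V$ is rational;

{\rm(b)} $V$ is ruled;

{\rm(c)} $V$ has a point of multiplicity $d-1$.

\noindent If $d\geq(M+4)/2$ and all multiplicities are at most $d-3$, then $V$ has no conic bundle structure.}
\medskip

The singularities need be neither isolated nor ordinary. We give two further examples, again for $M\geq5$ and $(M+3)/2\leq d\leq M$.

\medskip
{\bf Corollary 2.} {\it Let ${\rm Sing}\,V$ be a disjoint union of smooth irreducible varieties $B$ of dimension at most $M-5$. Assume that all fibres of the projectivized normal cone of $V$ along $B$ are smooth hypersurfaces of degree
$$
\mu_B\leq(d-2)\Bigl(1-\frac{\dim B}{M-1}\Bigr).
$$
Then $V$ is not ruled.}

\medskip
{\bf Corollary 3.} {\it Assume that at each singular point, in some analytic coordinates, the equation of $V$ is convenient and Newton non-degenerate, and its Newton polyhedron contains the point $\frac{d-3}{M}(1,\dots,1)$. Then $V$ is not ruled.}
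\medskip

For instance, Corollary 3 allows the singularities $z_1^{m_1}+\dots+z_M^{m_M}=0$ for which the harmonic mean of the exponents is at most $d-3$.

\subsection{Earlier results}

Non-rationality of individual Fano hypersurfaces of large dimension has mostly been deduced from birational rigidity, which requires index one. For smooth hypersurfaces see [IM,P1,dF1], and for factorial nodal quartic threefolds see [Me].

Our starting point is Pukhlikov's paper [P2]. There $d=M$, and ordinary points of multiplicity up to $M-2$ are allowed, subject to regularity conditions at all points of $V$. Quadratic singularities of rank at least $5$ are treated in [EP], also under regularity conditions. Without such conditions, still for $d=M$, de Fernex [dF2] covers ordinary points of multiplicity at most $2\sqrt M-7$. Liu and Zhuang [LZ] reach the multiplicity $M-6$ in dimension at least $250$. In index two, Pukhlikov [P3,P4] described the birational geometry of regular hypersurfaces of dimension at least $16$ with at most quadratic singularities of rank at least $13$.

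Where they apply, these results say more than ours, since we do not describe all Mori fibre structures. As regards non-rationality, Corollary 1 removes the regularity conditions, reaches the optimal multiplicity and allows any index $r\leq(M-1)/2$.

Much more is known about {\it very general} hypersurfaces. They are not ruled for $d\geq2\lceil(M+1)/3\rceil$ [K,Fi]. After [T,S], stable non-rationality has been established for all $d\geq4$ [Ht,BBPZ]. These theorems do not apply to a given singular hypersurface.

Several ideas used below have earlier sources. Divisibility of the degrees of unirulings by a prime is the obstruction found by Koll\'ar [K], by reduction to positive characteristic. Forcing a rational curve into a hypersurface by raising its order of tangency is the method of Vakil [Va] and Gathmann [G]. For lines it gives the equations behind the hypertangent divisors of [P1,P2]. Section 3 uses the principle that deformations of a generically finite map are concentrated along its ramification, cf.\ [Ho]. An inequality of a similar shape is known to be necessary for Cremona equivalence to a hyperplane [MP]. Our proof uses neither virtual fundamental classes nor reduction modulo $p$.

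\section{Start of the proof}

From now on $V$ is factorial and satisfies $(N_p)$. Set $\rho=(d-p)/r$. Then $(N_p)$ means that
\begin{equation}\label{rho}
\rho\geq1,\qquad b(E)\leq\rho\,(a(E)-b(E)).
\end{equation}
By adjunction, $a(E)-b(E)$ is the discrepancy of $E\cap Y$ over $V$. It is positive, so $V$ is terminal.

\subsection{Curves and valuations}

A {\it valuation} of a variety $X$ will mean $w=m\ord_T$, where $m\geq1$ is an integer and $T$ is a prime divisor on a smooth model. For a non-zero rational form $\omega$ of top degree, set $A_\omega(w)=m(\ord_T\omega+1)$. If $\omega$ generates the canonical sheaf at the centre of $w$, this is the log discrepancy $A_X(w)$. For the trivial valuation we set both numbers equal to $1$. We write $A$ for $A_V$.

Let $H=\{x_0=0\}\subset\PP$, $z_j=x_j/x_0$ and $f=F/x_0^d$. Near the generic point of $V$ write
$$
\omega_{\PP}=\frac{dz_1\wedge\dots\wedge dz_M}{f}=\omega'\wedge\frac{df}{f},
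\qquad\omega_V=\omega'|_V.
$$
The divisors of $\omega_\PP$ and $\omega_V$ are $-V-rH$ and $-rH|_V$. Therefore
$$
A_{\omega_\PP}(v)=A_\PP(v)-v(V)-r\,v(H),\qquad
A_{\omega_V}(w)=A(w)-r\,w(H).
$$

Let $\kappa\supset\CC$ be an algebraically closed field. A {\it curve on $X$ over $\kappa$} is a $\CC$-embedding $\CC(X)\to\kappa(u)$. One should think of it as the generic member of a family of maps $\PP^1\to X$ that covers $X$. For $s\in\PP^1(\kappa)$, the restriction $w_s$ of $\ord_s$ to $\CC(X)$ is either trivial or a valuation in the above sense. (A non-trivial restriction of a divisorial valuation to a subfield is divisorial, by Abhyankar's inequality.) We call $w_s$ the valuation of the curve at $s$.

Let
$$
\DD=T_{\PP^1_\kappa}\oplus(\Der_\CC\kappa\otimes\OO)
$$
be the sheaf of $\CC$-derivations on $\PP^1_\kappa$. It is globally generated and $H^1(\DD)=0$. A derivation {\it preserves} $s$ if it preserves the maximal ideal of $s$.

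\medskip
{\bf Lemma 1.} {\it Let $n=\dim X$, and let $\partial_1,\dots,\partial_n$ be sections of $\DD$ near $s$. Then
$$
\ord_s\omega(\partial_1,\dots,\partial_n)\geq A_\omega(w_s)-1.
$$
Equality holds if $\trdeg_\CC\kappa=n-1$ and the $\partial_i$ form a basis of $\DD$ at $s$. If $w_s$ is non-trivial and all $\partial_i$ preserve $s$, then the order is at least $A_\omega(w_s)$.}
\medskip

{\bf Proof.} The inequality is obvious for a trivial $w_s$, and this case does not occur if $\trdeg_\CC\kappa=n-1$. Let $w_s=m\ord_T$. At the generic point of $T=\{\varepsilon=0\}$ the form $\omega$ is a unit times
$$
\varepsilon^{\ord_T\omega+1}\,\frac{d\varepsilon}{\varepsilon}\wedge dh_2\wedge\dots\wedge dh_n,
$$
where the $h_j$ restrict to a transcendence basis of $\CC(T)$. The function $\partial\varepsilon/\varepsilon$ has a simple pole at $s$ if $\partial$ does not preserve $s$, and is regular otherwise. This gives both inequalities. If $\trdeg_\CC\kappa=n-1$, the values $h_j(s)$ form a transcendence basis of $\kappa$, which gives the equality. Q.E.D.
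\medskip

In particular, if $\trdeg_\CC\kappa=n-1$, then $\deg\DD=2$ implies
\begin{equation}\label{RH}
\sum_s(A_\omega(w_s)-1)=-2.
\end{equation}

\subsection{Systems of conditions}

{\bf Definition 3.} A {\it system} $\bw=(e;w_0;w_1,\dots,w_l)$ consists of an integer $e\geq1$, called its degree, a valuation $w_0$ of $V$, and an unordered list of valuations $w_1,\dots,w_l$ of $V$ with $A(w_i)>1$, such that
$$
\sum_{i=0}^l(A(w_i)-1)=re-2.
$$
Repetitions are allowed. A {\it solution} of $\bw$ is a curve $\beta$ of degree $e$ on $V$, with a marked point $s_0$, that has the valuations $w_0,\dots,w_l$ at distinct points $s_0,\dots,s_l$.
\medskip

By (\ref{RH}), every marked curve on $V$ over a field of transcendence degree $M-2$ is a solution of a unique system.

Let $K$ be an algebraic closure of $\CC(V)$, and let $y=(1,y_1,\dots,y_M)\in V(K)$ be the tautological point. Denote by $n(\bw)$ the number of isomorphism classes of triples $(\beta,s_0,x)$, where $(\beta,s_0)$ is a solution of $\bw$ over $K$ and $x\in\PP^1(K)$ satisfies $\beta(x)=y$. This is the number of solutions through a general point.

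\medskip
{\bf Lemma 2.} {\it {\rm(i)} After a reparametrization, every solution is defined over an algebraically closed subfield of transcendence degree $M-2$.

{\rm(ii)} The number $n(\bw)$ is finite.

{\rm(iii)} For every valuation $w$ of $V$, the number of points $s\neq s_0$ with $w_s=w$ is the same for all solutions of $\bw$.}
\medskip

{\bf Proof.} (i) Move three points with non-trivial valuations to $0,1,\infty$. Let $\kappa$ be the algebraic closure of the field of definition of the resulting map. The image $\Lambda$ of $\DD$ in the constant sheaf $\Der_\CC(\CC(V),\kappa(u))$ is a globally generated bundle of rank $M-1$. By Lemma 1 its degree is at most $2$, so $h^0(\Lambda)\leq M+1$.

A global section of $\DD$ that kills $\CC(V)$ preserves the three chosen points. Hence it comes from $\Der_\CC\kappa$, kills the coefficients of the map, and is zero. Thus $3+\trdeg_\CC\kappa\leq M+1$. The opposite inequality follows from $\CC(V)\subset\kappa(u)$.

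(ii) To have the valuation $m\ord_T$ at $s$ means two things. First, the curve, lifted to a fixed smooth model, meets $T$ at $s$ with multiplicity exactly $m$. This is a constructible condition. Second, $s$ goes to the generic point of $T$. This condition is preserved by generization. By (i), the generically parametrized solutions have the maximal possible transcendence degree $M+1$, so they are generic points of components of a constructible set. Hence they form finitely many families. Each is an $(M-2)$-dimensional family of unparametrized curves, and its universal curve is generically finite over $V$. There are finitely many choices for $s_0$.

(iii) By (i) and (\ref{RH}), we have $A(w_s)=1$ at all points other than $s_0,\dots,s_l$. This settles the case $A(w)>1$. If $A(w)=1$, then $w=\ord_T$ for a prime divisor $T\subset V$, because $V$ is terminal. This divisor is cut out by a form of some degree $k$, and the number in question is $ke-\sum_{i=0}^lw_i(T)$. Q.E.D.

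\subsection{The crucial fact}

{\bf Proposition 1.} {\it For every system $\bw$, the number $n(\bw)$ is divisible by $p$.}
\medskip

The proof occupies Sections 2 and 3.

\medskip
{\bf Proof of the theorem.} Suppose that $\CC(V)$ is the function field of a smooth conic $C$ over a subfield $k\supset\CC$. Choose a closed point of $C$ of degree $\delta\leq2$, with $\delta=1$ if $V$ is ruled. The curve $C_{\bar k}\cong\PP^1_{\bar k}$, marked by a point above the chosen one, is a solution of some system $\bw$. All its valuations are trivial on $k$, and $w_0$ occurs exactly $\delta$ times.

By Lemma 2(iii) the same is true for any solution $\beta$ of $\bw$. So the functions in $k$ are constant on $\beta$, and $\beta$ is a map of degree one onto the corresponding base change of $C$. The condition $\beta(x)=y$ determines both the embedding $k\to K$ and the point $x$. Therefore $n(\bw)=\delta$, and $p$ divides $\delta$. This is impossible for $p=2$, $\delta=1$, and also for $p=3$. Q.E.D.

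\medskip
{\bf Proof of the corollaries.} In all cases $V$ is factorial. In Corollaries 1 and 2, blowing up the singular locus is a good resolution. Over a component $B$ of multiplicity $\mu_B$ we have $a(E)=M-1-\dim B$ and $b(E)=\mu_B$. This gives Corollary 2. For a point, (\ref{NF}) holds if $\mu_B\leq d-p$. A hypersurface with a point of multiplicity $d$ is a cone, so Corollary 1 follows.

For Corollary 3, take at each singular point a projective toric log resolution which is an isomorphism outside that point [O]. Its exceptional divisors $E$ correspond to positive integer weight vectors. If $k\geq M$ is the sum of the weights, then $a(E)=k-1$ and $b(E)\leq k(d-3)/M$. Now blow up all components of all $E\cap Y$. We get a good resolution, on which every exceptional divisor meeting $Y$ has
$$
a=k,\qquad b\leq k(d-3)/M+1\leq k(d-2)/M
$$
for one of these $k$. So $(N_2)$ holds. Q.E.D.

\section{Curves in the ambient space}

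We compare the curves on $V$ with the curves in $\PP$ that have a contact of order $q$ with $V$ at $y$. Here, for curves of degree $e$, the number $q$ is the power of $p$ with
$$
e<q\leq pe.
$$

\subsection{Ambient systems}

For a valuation $v$ of $\PP$ set
$$
b(v)=v(V),\qquad c(v)=A_\PP(v)-v(V)-1.
$$
We call $v$ {\it admissible} if $1\leq b(v)\leq\rho\,c(v)$. Its centre is then a proper subvariety of $V$.

\medskip
{\bf Definition 4.} An {\it ambient system} $\bv=(e;v_0;v_1,\dots,v_l)$ consists of a degree $e\geq1$, a valuation $v_0$ with $b(v_0)\geq1$ and $c(v_0)\geq-1$, and an unordered list of admissible valuations $v_1,\dots,v_l$, such that
$$
\sum_{i=0}^lc(v_i)=re-2,\qquad\sum_{i=0}^lb(v_i)=de-q.
$$
A {\it solution} of $\bv$ over $\kappa\supset K$ is a curve on $\PP$ given by a vector of coprime polynomials
$$
\gamma=(\gamma_0,\dots,\gamma_M)=yu^e+\gamma^{(1)}u^{e-1}+\dots+\gamma^{(e)},
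$$
which has the valuations $v_0,\dots,v_l$ at distinct points $s_0=0,s_1,\dots,s_l\in\kappa$ and satisfies
\begin{equation}\label{F}
F(\gamma)=\theta\prod_{i=0}^l(u-s_i)^{b(v_i)},\qquad\theta\in\kappa^*.
\end{equation}

The valuation of a solution at $\infty$ is $q\ord_V$. Let $\partial_1,\dots,\partial_M$ be global sections of $\DD$ preserving $0$ and $\infty$. Lemma 1 gives
\begin{equation}\label{det}
\omega_\PP(\partial_1,\dots,\partial_M)=\frac{Q(u)\,\xi(u)}{\gamma_0(u)^r},
\qquad Q=u\prod_{i=0}^l(u-s_i)^{c(v_i)},
\end{equation}
where $\xi$ is a polynomial. The left-hand side is regular at $\infty$ and $\deg Q=re-1$. Hence $\deg\xi\leq1$.

Consequently these derivations, restricted to $\CC(\PP)$, generate a bundle of rank $M$ and degree at most $1$. Its space of sections has dimension at most $M+1$. As in Lemma 2, it follows that the coefficients of $\gamma$ generate a field of transcendence degree at most $M+1$ over $\CC$, and so at most $2$ over $K$. By the argument of Lemma 2(ii), the solutions of transcendence degree $2$ over $K$ are the generic points of finitely many surfaces $Z$ in the affine $K$-space with coordinates $\gamma^{(1)},\dots,\gamma^{(e)}$.

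Rescaling $u$ defines an action of ${\bf G}_m$ on this space, for which $\gamma^{(j)}$ has weight $j$. The action preserves solutions, and so it preserves each $Z$. The function $\theta$ is regular on $Z$ and has weight $q$. For a one-dimensional orbit $O$, let $\mu(O)$ be the multiplicity of its closure in the divisor of $\theta$, summed over all the surfaces $Z$.

\subsection{Limits on the hypersurface}

{\bf Definition 5.} A {\it tail} $\alpha=(e;v_1,\dots,v_l)$ is a degree $e\geq1$ together with a list of admissible valuations such that $\sum c(v_i)=re-1$.
\medskip

For a tail we have
$$
k_\alpha:=de-\sum b(v_i)\geq de-\rho(re-1)>pe\geq q.
$$
Adding the valuation $v_0=(k_\alpha-q)\ord_V$ therefore gives an ambient system, which we denote by $\bv(\alpha)$.

Let $\bv$ be any ambient system and $O$ an orbit with $\mu(O)>0$. Consider a solution $\gamma$ with coefficients in $\kappa[[t]]$ whose reduction $\bar\gamma$ modulo $t$ lies in $O$. Such solutions exist: take a formal arc on $Z$ that meets $O$ and is not contained in it. Write
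$$
\bar\gamma=g\beta,
$$
where $g$ is a monic polynomial and the components of $\beta$ are coprime. Then $\beta$ is a curve on $V$, possibly constant, and $\beta(\infty)=y$. We call the triple $(\beta,0,\infty)$ the {\it root} of $O$.

For $i\geq1$, choose a form $h$ vanishing on the centre of $v_i$ but not on $V$. The point $s_i$ is a zero of the polynomial $h(\gamma)$, whose leading coefficient $h(y)$ is a unit. So, after extracting a root of $t$, all $s_i$ belong to $\kappa[[t]]$. Let $\bar s_i$ be their reductions.

\medskip
{\bf Proposition 2.} {\it One of the following two cases holds.

{\rm(a)} The curve $\beta$ is non-constant and unramified at $\infty$. The pair $(\beta,0)$ is a solution of some system $\bw'$. The valuations of $\beta$ at the zeros of $g$ are non-trivial.

{\rm(b)} $\beta=y$ and $g=u^{e-e'}(u-\lambda)^{e'}$, where $\lambda\neq0$ and $e'\geq1$. Each $\bar s_i$ is $0$ or $\lambda$. The degree $e'$ and the valuations $v_i$ with $\bar s_i=\lambda$ form a tail. If $e'=e$, then the centre of $v_0$ is $V$.

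In both cases the orbit $O$ has trivial stabilizer.}
\medskip

{\bf Proof.} Rescaling $u$ and changing $t$, we may assume that $\bar\gamma$ is defined over $K$ and that $\theta=t^N$. Let $\bar\varphi\neq0$ be the reduction of
$$
f(\gamma)/\theta=\gamma_0^{-d}\prod(u-s_i)^{b(v_i)}.
$$
Extend a basis $\partial_1,\dots,\partial_{M-1}$ of $\Der_\CC K$ to $\kappa$, and let it act on $\kappa[[t]]$ coefficientwise. To the derivations $\partial_a$, $u\partial_u$, $t\partial_t$ we attach the vectors
$$
(\partial_a\beta,\ \partial_a\log\bar\varphi),\qquad
(u\partial_u\beta,\ u\partial_u\log\bar\varphi),\qquad(0,N)
$$
in $\Der_\CC(\CC(V),\kappa(u))\oplus\kappa(u)$. The determinant of any $M$ of these vectors, computed by means of $\omega_V$, is the reduction of (\ref{det}). So it has the form
\begin{equation}\label{detbar}
\bar Q\,\bar\xi/\bar\gamma_0^{\,r},\qquad\deg\bar\xi\leq1.
\end{equation}
Let $\Lambda$ be the sheaf on $\PP^1_\kappa$ generated by these vectors. Projection to the first summand gives an exact sequence
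$$
0\to\Lambda''\to\Lambda\to\Lambda'\to0.
$$
The sheaf $\Lambda'$ is globally generated. It equals $\beta^*T_V$ near $\infty$, since $\beta(\infty)=y$. The sheaf $\Lambda''$ contains the constants. So both have non-negative degree, and by (\ref{detbar})
\begin{equation}\label{one}
\deg\Lambda'+\deg\Lambda''\leq1.
\end{equation}

For $s\neq0,\infty$, put $e_s=\ord_sg$ and $c_s=\sum_{\bar s_i=s}c(v_i)$. We shall use the following observation.

\smallskip
$(*)$ {\it Suppose that $e_s>0$, the valuation of $\beta$ at $s$ is trivial, and one of the determinants has order $0$ at $s$. Then $\bar\varphi$ has a pole at $s$.}
\smallskip

\noindent Indeed, here $\ord_s\bar\gamma_0=e_s$, so (\ref{detbar}) gives $c_s\leq re_s$. By admissibility,
$\ord_s\bar\varphi\leq\rho re_s-de_s=-pe_s$.

\smallskip
{\it Case 1: $\beta$ is non-constant.} Then $u\partial_u\beta$ is a non-zero section of $\Lambda'$ vanishing at $\infty$. By (\ref{one}), $\deg\Lambda'=1$, the zero is simple, and $\Lambda''=\OO$. In particular, $\beta$ is unramified at $\infty$.

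The $M$ sections $\partial_a\beta$, $u\partial_u\beta$ form a basis of $H^0(\Lambda')$, and $u^2\partial_u\beta$ is also a section. Hence there are $\delta\in\Der_\CC K$ and $a\in K$ such that
$$
D=\delta-(u^2+au)\partial_u
$$
kills the subfield $\CC(V)\subset K(u)$ defined by $\beta$. Clearly $\delta\neq0$.

We claim that $D$ preserves a point $s\in\PP^1(K)$ if and only if $w_s$ is non-trivial. If $w_s$ is non-trivial, then $s$ is a zero of a function killed by $D$, so $D$ preserves $s$. If $w_s$ is trivial, evaluation at $s$ embeds $\CC(V)$ in $K$, and $K$ is algebraic over the image. Were $s$ preserved by $D$, the derivation $\delta$ would kill this image and vanish. This proves the claim. In particular, the valuation at $0$ is non-trivial.

Choose a coordinate taking the values $0,1,\infty$ at three points preserved by $D$. In this coordinate $D=\delta$. Therefore $(\beta,0)$ is defined over $\ker\delta$, an algebraically closed field whose transcendence degree must be $M-2$. So it is a solution of a system.

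Finally, suppose that $w_s$ is trivial at a zero $s$ of $g$. Then $s\neq0$, and the vectors $\partial_a\beta$, $u\partial_u\beta$ span $\beta^*T_V$ at $s$. By $(*)$, $\bar\varphi$ has a pole at $s$. But $(0,D\log\bar\varphi)$ is a local section of $\Lambda''=\OO$, so $D\log\bar\varphi$ is regular at $s$. Thus $D$ preserves $s$, contrary to the claim. We obtain (a).

\smallskip
{\it Case 2: $\beta=y$.} Here $\bar\gamma_0=g$, and $g\neq u^e$ because $O$ is not the origin. The determinant of the vectors attached to $\partial_1,\dots,\partial_{M-1},t\partial_t$ is a non-zero constant. Let $s\neq0$ be a zero of $g$. Then (\ref{detbar}) gives $c_s\geq re_s-1$, and by $(*)$ the section $u\partial_u\log\bar\varphi$ of $\Lambda''$ has a pole at $s$. By (\ref{one}) there is only one such point $s=\lambda$.

The determinant attached to $\partial_1,\dots,\partial_{M-1},u\partial_u$ has a pole at $\lambda$. Hence $c_\lambda=re_\lambda-1$. If $g(\bar s_i)\neq0$, then $y$ lies in the centre of $v_i$. This is possible only if $i=0$ and that centre is $V$. We obtain (b).

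An element of the stabilizer of $O$ fixes the non-zero derivative of $\beta$ at $\infty$ in case (a), and the point $\lambda$ in case (b). So it is trivial. Q.E.D.

\medskip
{\bf Proposition 3.} {\it For every ambient system, $\sum_O\mu(O)\equiv0\pmod p$.}
\medskip

{\bf Proof.} Consider one surface $Z$. It contains the origin, where $\theta$ vanishes. So the divisor of $\theta$ is non-empty, and by Proposition 2 the action of ${\bf G}_m$ on $Z$ is faithful. Choose a rational function $h$ of weight $1$.

On the normalization of $Z$, each one-dimensional orbit $O$ has a stabilizer of some order $\sigma_O\leq e$, since all the weights are at most $e$. The function $\theta/h^q$ is invariant, so it is a rational function on the complete curve of orbits. Its divisor on that curve has degree zero, which means that
$$
\sum_O\frac{\ord_O\theta}{\sigma_O}=\sum_O\frac{q}{\sigma_O}\,\ord_Oh.
$$
By Proposition 2, the left-hand side is the contribution of $Z$ to $\sum\mu(O)$. Since $q>e$ is a power of $p$, each $q/\sigma_O$ lies in $p{\bf Z}_{(p)}$. Q.E.D.

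\subsection{Lifting a system}

Let $W_0\to\PP$ be the resolution given by $(N_p)$. It is the blow up of an ideal sheaf $I_0$ whose zero set has codimension at least $2$. A {\it tower} is a sequence
$$
W_J\to\dots\to W_1\to W_0
$$
in which $W_j\to W_{j-1}$ is the blow up of a smooth irreducible subvariety $B_j$ of the strict transform $Y_{j-1}$ of $V$. We require that $B_j$ have codimension at least $2$ in $Y_{j-1}$ and normal crossings with the exceptional divisors. Let $I_j$ be the ideal of $B_j$.

Every $W_j$ is a good resolution satisfying (\ref{rho}). Indeed, for the new divisor
$$
b=1+\sum_{E\supset B_j}b(E),\qquad
a-b={\rm codim}(B_j,Y_{j-1})-1+\sum_{E\supset B_j}(a(E)-b(E)),
$$
and $\rho\geq1$.

A tower {\it resolves} a system $\bw$ if the centres of all $w_i$ on $Y_J$ are divisors. By principalization of ideals [Hi], any tower can be extended to one that resolves a given system. For any system of degree $e$, set
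$$
\nu_j(\bw)=\sum_{i=0}^lw_i(I_j),\qquad\nu(\bw)=(\nu_0(\bw),\nu_1(\bw),\dots).
$$
Then
\begin{equation}\label{bound}
\sum_j\nu_j(\bw)\leq Ce,
\end{equation}
where $C$ depends only on $V$ and $I_0$. Indeed, $\sum_{j\geq1}w_i(I_j)\leq A(w_i)-1$, and $I_0$ contains a form of fixed degree that does not vanish on $V$.

Now assume that the tower resolves $\bw$, and write $w_i=m_i\ord_{T_i}$ with $T_i\subset Y_J$. If $T_i$ is exceptional over $V$, let $E_i\subset W_J$ be the exceptional divisor with $E_i\cap Y_J=T_i$. Otherwise, let $E_i$ be a prime divisor that contains $T_i$ and is smooth and transversal to $Y_J$ at the generic point of $T_i$. In this case $a(E_i)=b(E_i)=0$. For equal divisors $T_i$ we make the same choice.

At the generic point of $T_i$, let $v_i$ be the monomial valuation with weight $m_i$ on $E_i$ and weight $j_i\geq0$ on $Y_J$. For $j_i=0$ this means $m_i\ord_{E_i}$. Then
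$$
c(v_i)=A(w_i)-1,\qquad b(v_i)=j_i+m_ib(E_i),\qquad
m_ib(E_i)\leq\rho\,c(v_i),
$$
where the inequality follows from (\ref{rho}).

For $i\geq1$, take $j_i=0$ if $b(E_i)>0$ and $j_i=1$ otherwise. Since $c(v_i)\geq1$ and $\rho\geq1$, the valuation $v_i$ is admissible. Define $j_0$ by the equation $\sum_{i\geq0}b(v_i)=de-q$. Then
$$
j_0\geq de-q-\rho(re-2)=pe-q+2\rho>0.
$$
We obtain an ambient system $\bv$, called the {\it lift} of $\bw$. Note that the centre of $v_i$ on $W_J$ meets $Y_J$ exactly in $T_i$, and that $v_i(I_j)=w_i(I_j)$.

\medskip
{\bf Proposition 4.} {\it Let $\bv$ be the lift of $\bw$. Suppose that in case {\rm(a)} of Proposition {\rm2} the system $\bw'$ also has degree $e$. Then:

{\rm(i)} $\nu(\bw')\geq\nu(\bw)$ in the lexicographic order;

{\rm(ii)} if equality holds, $\gamma$ defines a morphism $\PP^1_{\kappa[[t]]}\to W_J$;

{\rm(iii)} if, in addition, the tower resolves $\bw'$, then the points $\bar s_i$ are distinct, $\beta$ has the valuation $w_i$ at $\bar s_i$, and $\bw'=\bw$.}
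\medskip

{\bf Proof.} Since $g=1$, the solution $\gamma$ defines a morphism $\PP^1_{\kappa[[t]]}\to\PP$. Suppose that it lifts to the variety on which $I_j$ is defined. The pull-back of $I_j$ defines a subscheme that is finite over $\kappa[[t]]$. Its length is at least $\nu_j(\bw)$ on the generic fibre, and equals $\nu_j(\bw')$ on the closed fibre. So $\nu_j(\bw')\geq\nu_j(\bw)$. In case of equality the subscheme is flat, hence a Cartier divisor, and the morphism lifts to $W_j$. This proves (i) and (ii).

In (iii), every non-trivial valuation of $\beta$ has a divisorial centre on $Y_J$. The point $\bar s_i$ is mapped into $T_i$, so the valuation there is $w=m\ord_{T_i}$ for some $m$. Let $\Sigma$ be the set of indices $i'$ with $\bar s_{i'}=\bar s_i$. The divisors $T_{i'}$, $i'\in\Sigma$, all coincide. Pulling back the equation of $E_i$, we get $m\geq\sum_\Sigma m_{i'}$. Hence
$$
A(w)-1\geq\sum_{i'\in\Sigma}(A(w_{i'})-1),
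$$
with equality only if $\Sigma=\{i\}$ and $m=m_i$. For both systems the total of the numbers $A-1$ is $re-2$. So equality holds at every point, and $\beta$ has no other valuations with $A>1$. Q.E.D.

\subsection{The induction}

The multiplicities $\mu(O)$ may be hard to compute. We only need to know that they are the same for all solutions of a given system.

\medskip
{\bf Proposition 5.} {\it Let $\bv$ be an ambient system of degree $e$.

{\rm(i)} For each system $\bw'$ with $n(\bw')\neq0$ there is an integer $\mu(\bw')$ with the following property. For every triple counted by $n(\bw')$, the sum of $\mu(O)$ over the orbits with this root equals $\mu(\bw')$.

{\rm(ii)} If $\bv$ is the lift of $\bw$ and $n(\bw)\neq0$, then $\mu(\bw)=1$.

{\rm(iii)} There are integers $n(\alpha)$, depending only on the tail $\alpha$, such that the sum of $\mu(O)$ over the orbits of type {\rm(b)} is an integer linear combination of the $n(\alpha)$ with $\deg\alpha\leq e$. If $\bv$ is a lift, only tails of degree less than $e$ occur. If $\bv=\bv(\alpha)$, the only tail of degree $e$ that occurs is $\alpha$, and its coefficient is $1$.}
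\medskip

The proof is given in Section 3.

\medskip
{\bf Proof of Proposition 1.} We show by induction on $e$ that $p$ divides $n(\bw)$ and $n(\alpha)$ for all systems and tails of degree $e$. Assume this for all smaller degrees.

Call a system $\bw$ of degree $e$ {\it bad} if $p$ does not divide $n(\bw)$. Suppose that $\bw$ is bad. Take a tower resolving $\bw$, and apply Propositions 3 and 5 to the lift of $\bw$. By the induction hypothesis,
$$
n(\bw)+\sum_{\bw'\neq\bw,\ \deg\bw'=e}\mu(\bw')\,n(\bw')\equiv0\pmod p.
$$
So there is a bad system $\bw'\neq\bw$ with $\mu(\bw')>0$. By Proposition 4, either $\nu(\bw')>\nu(\bw)$, or the two vectors are equal and the tower does not resolve $\bw'$. Extend the tower so that it resolves $\bw'$. The new entries of $\nu(\bw)$ are zero. In the second case some new entry of $\nu(\bw')$ is positive. So in both cases $\nu(\bw')>\nu(\bw)$ on the extended tower.

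Repeating this step, we get an infinite, strictly increasing sequence of vectors with non-negative integer entries, which we pad with zeros. By (\ref{bound}) their sums are bounded. The entries stabilize one after another, and the limit vector has finite support and is strictly greater than every term. But a term that agrees with the limit up to the last non-zero entry of the limit cannot be smaller than it. This contradiction shows that there are no bad systems.

Finally, let $\alpha$ be a tail of degree $e$. Apply Propositions 3 and 5 to $\bv(\alpha)$. All terms except $n(\alpha)$ are now known to be divisible by $p$. Hence so is $n(\alpha)$. Q.E.D.

\section{The technique of local deformations}

\subsection{Patching}

Let $\YY$ be a smooth affine variety with a smooth morphism $\tau\colon\YY\to{\bf A}^1$. Assume that $\YY_0=\{\tau=0\}$ is irreducible of dimension $n$, with function field $L$. Let $\iota\colon L\to\kappa(u)$ be a curve with $\trdeg_\CC\kappa=n-1$. Let $S\subset\PP^1(\kappa)$ be a non-empty finite set, and put $R=\OO(\PP^1_\kappa\setminus S)$. We assume that $\iota$ is {\it \'etale outside} $S$. This means that $\iota$ maps $\CC[\YY_0]$ to $R$ and identifies $\DD$ with $\iota^*T_{\YY_0}$ outside $S$.

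For $s\in S$, let $\hat\OO_s\cong\kappa[[z]]$ be the completed local ring and $\hat K_s$ its field of fractions. For $B=R$ or $B=\hat K_s$, a {\it deformation over $B$} is a $\CC$-algebra homomorphism
$$
\CC[\YY]\to B[[t]],\qquad\tau\mapsto t^N,
$$
that reduces to $\iota$ modulo $t$. We allow $t$ to be replaced by its roots, so all the sets below are direct limits over $N$.

Let $G(B)=\exp(t\,\DD(B)[[t]])$, where $\DD(\hat K_s)=\DD\otimes\hat K_s$. Define the groups $G(\hat\OO_s)$ and $G(\PP^1)$ in the same way. Deformations over $B$ exist because $\tau$ is smooth. If two of them agree modulo $t^k$, then modulo $t^{k+1}$ they differ by a section of $\iota^*T_{\YY_0}=\DD$ over $B$. Hence $G(B)$ acts simply transitively on the deformations over $B$.

A {\it global class} is a $G(\PP^1)$-orbit of deformations over $R$. A {\it local class at $s$} is a $G(\hat\OO_s)$-orbit of deformations over $\hat K_s$.

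\medskip
{\bf Lemma 3.} {\it Restriction is a bijection from the set of global classes to the product, over $s\in S$, of the sets of local classes.}
\medskip

{\bf Proof.} Fix one deformation over $R$. The map in question becomes
$$
G(\PP^1)\backslash G(R)\to\prod_{s\in S}G(\hat\OO_s)\backslash G(\hat K_s).
$$
Since $H^1(\DD)=0$, the map $\DD(R)\to\bigoplus_s\DD(\hat K_s)/\DD(\hat\OO_s)$ is onto. Applying this at each order in $t$ gives surjectivity. If an element of $G(R)$ lies in every $G(\hat\OO_s)$, then its logarithm is regular on $\PP^1$. This gives injectivity. Q.E.D.
\medskip

We need two remarks on local classes.

\smallskip
{\bf Remark 1.} The set of local classes at $s$ depends only on the valuation that $\iota$ defines on $L$ at $s$. Indeed, let this valuation be $m\ord_T$. The ring $\hat\OO_s$ is obtained from the local ring of $T$ by strict henselization, extraction of an $m$-th root of a uniformizer, and completion. So it is determined up to an isomorphism over that local ring. The group $G(\hat\OO_s)$ is intrinsic, since $\DD(\hat\OO_s)$ consists of all $\CC$-derivations of $\hat\OO_s$. Shrinking $\YY$ changes nothing, because a deformation over $\hat K_s$ extends to the local ring of the divisor $\YY_0$.

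\smallskip
{\bf Remark 2.} By {\it coordinates} at $s$ we mean a uniformizer of $\hat\OO_s$ together with $n-1$ elements whose residues form a transcendence basis of $\kappa$. Suppose that $n$ elements of $\hat\OO_s[[t]]$ reduce to coordinates. Then, working order by order, one finds an element of $G(\hat\OO_s)$ that makes them independent of $t$. Also, a deformation is determined by the images of any $n$ functions that restrict to a transcendence basis of $L$.

\subsection{A product formula}

Fix an ambient system $\bv$. Let $\PP^\circ\subset\PP\setminus H$ be an affine open set such that $V^\circ=V\cap\PP^\circ$ is non-empty and smooth. It will be specified in Sec.\ 3.3. Set
$$
\YY=\{(x,\varphi,U,\tau)\in\PP^\circ\times{\bf G}_m^2\times{\bf A}^1\mid f(x)=\tau\varphi\}.
$$
Then $\YY_0=V^\circ\times{\bf G}_m^2$ and $L=\CC(V)(\varphi,U)$, so $n=M+1$.

Let $\kappa$ be the algebraic closure of $K(\lambda)$, where $\lambda$ is a variable. Let $\psi$ be the quotient of a general linear form by $x_0$. We consider pairs $(\beta,\bar\varphi)$ over $\kappa$ of two kinds.

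\smallskip
(a) Start from a triple counted by $n(\bw')$, where no centre of a valuation of $\bw'$ meets $V^\circ$. Put its marked points $s_0,x$ at $0,\infty$, and rescale the coordinate by $\lambda$. This gives $\beta$. Let $S$ consist of $\infty$ and the points that $\beta$ does not map to $V^\circ$. Let $\bar\varphi$ be any function with zeros and poles in $S$ such that $\bar\varphi u^q$ has the value $\psi(y)$ at $\infty$.

\smallskip
(b) Take $\beta=y$, $S=\{0,\lambda,\infty\}$ and $\bar\varphi=\psi(y)\,u^{k-q}(u-\lambda)^{-k}$, where $k>0$.
\smallskip

In (a), the valuations $w_s$, $s\in S\setminus\{\infty\}$, form a finite list, which by Lemma 2(iii) depends only on $\bw'$ and $V^\circ$. We choose the numerator of $\psi$ so that it vanishes on none of their centres. Put
$$
\zeta=U(\varphi U^q/\psi-1).
$$

{\bf Lemma 4.} {\it The triple $(\beta,\bar\varphi,u)$ defines a curve $\iota$ on $\YY_0$ with the following properties.

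{\rm(i)} At $s\in S\setminus\{\infty\}$, its valuation is the Gauss extension
$$
\sum h_{ij}\varphi^iU^j\mapsto\min\,(w_s(h_{ij})+i\ord_s\bar\varphi+j\ord_su),
\qquad h_{ij}\in\CC(V).
$$

{\rm(ii)} The functions $1/U$, $\zeta$ and a transcendence basis of $\CC(V)$ are coordinates at $\infty$.

{\rm(iii)} The curve $\iota$ is \'etale outside $S$.}
\medskip

{\bf Proof.} In case (a), use Lemma 2(i) to choose a coordinate $z$ in which $\beta$ is defined over an algebraically closed field $\kappa_0\subset K$ of transcendence degree $M-2$. We may assume that $z$ is finite on $S$ and vanishes at $s_0$. The point $x$ is $z=\eta$, where $\eta$ is transcendental over $\kappa_0$. We may take $u=\lambda z/(z-\eta)$.

The divisor of $\bar\varphi u^q$ is defined over $\kappa_0$, so it is the divisor of some $\Theta\in\kappa_0(z)$. Therefore
$$
\bar\varphi u^q=\chi(\eta)\,\Theta(z),\qquad\mbox{where }\chi=\psi(\beta)/\Theta\in\kappa_0(z).
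$$
The function $\chi$ is non-constant, since $\psi(\beta)$ has a zero outside $S$. At $s\in S\setminus\{\infty\}$, the leading coefficients of $\bar\varphi u^q$ and $u$ are $\chi(\eta)$ and $\lambda/(z(s)-\eta)$, up to factors in $\kappa_0^*$. They are algebraically independent over $\kappa_0$. This proves (i), and shows that $\iota$ is an embedding. The value of $\zeta$ at $u=\infty$ is $-\lambda\eta\chi'(\eta)/\chi(\eta)$. It is transcendental over $K$, which proves (ii).

In case (b), the values of $u$ at $\lambda$, of $\bar\varphi/u^{k-q}$ at $0$ and of $\zeta$ at $\infty$ are $\lambda$, $\psi(y)(-\lambda)^{-k}$ and $k\lambda$. Each is transcendental over $K$, which gives (i) and (ii).

For (iii), apply (\ref{RH}) to $\iota$ and the form
$$
\Omega=\omega_V\wedge\frac{d\varphi}{\varphi}\wedge\frac{dU}{U}.
$$
For the valuation in (i), $A_\Omega$ equals $A_{\omega_V}(w_s)$ in case (a) and $0$ in case (b). So in both cases the points of $S\setminus\{\infty\}$ contribute exactly $-2$. By (ii), the point $\infty$ contributes $0$. All other points are mapped to $\YY_0$, where $\Omega$ is regular and nowhere zero, so their contributions are non-negative. Hence these contributions vanish, and (iii) follows from Lemma 1. Q.E.D.
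\medskip

We now single out the deformations that come from solutions of $\bv$. Call a deformation over $\hat K_s$ {\it meromorphic} if its image lies in the field of fractions of $\hat\OO_s[[t]]$. It then embeds $\CC(\YY)=\CC(\PP)(U,\tau)$ in that field. Every prime divisor $C\neq\{t=0\}$ of ${\rm Spec}\,\hat\OO_s[[t]]$ defines a possibly trivial valuation $v_C$ of $\PP$. It also has a degree, $\deg C=(C\cdot\{t=0\})$.

Let $s\neq\infty$, let $d_s\geq0$ be an integer, and let $\Sigma_s$ be a sublist of $v_1,\dots,v_l$. A meromorphic deformation has {\it type} $(d_s,\Sigma_s)$ if the following conditions hold.

\smallskip
(1) The function $U$ lies in $\hat\OO_s[[t]]$. It is then a unit for $s\neq0$. For $s=0$ it defines a divisor $C_0$ of degree one, and we require $v_{C_0}=v_0$.

(2) $\sum_C\deg C\cdot v_C(H)=d_s$.

(3) The valuations $v_C$ with $C\neq C_0$ and $v_C(V)>0$, each taken $\deg C$ times, make up the list $\Sigma_s$.
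\smallskip

These conditions are intrinsic. Let $n_s(d_s,\Sigma_s)$ be the number of local classes of the given type. By Remark 1 and Lemma 4(i), for fixed $\bv$ it depends only on the type and on
\begin{equation}\label{data}
w_s,\qquad\ord_s\bar\varphi,\qquad\ord_su.
\end{equation}

Call a deformation at $\infty$ {\it regular} if all $x_j/x_0$, $1/U$ and $\zeta$ lie in $\hat\OO_\infty[[t]]$. There is exactly one regular local class. Uniqueness follows from Lemma 4(ii) and Remark 2. For existence, make the coordinates of Lemma 4(ii) independent of $t$, and solve the equation $f=\tau\psi U^{-q}(1+\zeta/U)$ by Hensel's lemma.

A {\it branch} at $(\beta,\bar\varphi)$ is a solution $\gamma$ of $\bv$ with coefficients in $\kappa[[t]]$ such that
$$
\theta=\psi(y)\,t^N,\qquad\bar\gamma=g\beta\mbox{ for some }g,\qquad
f(\gamma)/t^N\equiv\bar\varphi\pmod t.
$$
Branches are taken up to the automorphisms of $\kappa[[t]]$ that are trivial on $K[[t]]$ and modulo $t$.

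\medskip
{\bf Lemma 5.} {\it {\rm(i)} Let $\bar\gamma\in O(\kappa)$ be a generic point of a one-dimensional orbit $O$. Then $\mu(O)$ is the number of solutions over $\kappa[[t]]$ with reduction $\bar\gamma$ and $\theta=\psi(y)t^N$, taken up to the same automorphisms.

{\rm(ii)} Suppose that for every branch at $(\beta,\bar\varphi)$ the zeros of $g$ and the points $\bar s_i$ lie in $S$. Then the number of branches at $(\beta,\bar\varphi)$ is
\begin{equation}\label{product}
\sum\ \prod_{s\in S\setminus\{\infty\}}n_s(d_s,\Sigma_s).
\end{equation}
The sum runs over all decompositions $e=\sum d_s$ and all decompositions of the list $v_1,\dots,v_l$ into sublists $\Sigma_s$. A product with a zero factor is taken to be zero.}
\medskip

{\bf Proof.} (i) Take a coordinate function $h$ on the space of coefficients that does not vanish on $O$. The element $h(\bar\gamma)$ is transcendental over $K$. So each class has exactly one representative with $h(\gamma)=h(\bar\gamma)$. For such a solution $h$ and $\theta$ are algebraically independent over $K$, so it is a generic point of one of the surfaces $Z$. Thus we are counting the Puiseux solutions of $\theta=\psi(y)\tau$, centred at $\bar\gamma$, on the reduced curves $Z_\kappa\cap\{h=h(\bar\gamma)\}$. On each curve their number is the order of $\theta$ at $\bar\gamma$. These curves are geometric generic fibres of $h$, so the orders add up to $\mu(O)$.

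(ii) A branch defines a deformation over $R$ by
$$
x=\gamma,\qquad\varphi=f(\gamma)/t^N,\qquad U=u.
$$
It is regular at $\infty$, and its types at the other points of $S$ are as in (\ref{product}).

Conversely, take a deformation over $R$ with these local properties. By Weierstrass preparation, the denominators of any function at the points of $S$ can be cleared by a polynomial in $u$ over $\kappa[[t]]$. The result is a formal section of a line bundle on $\PP^1$, hence a polynomial. So the deformation is given by rational functions of $u$ over $\kappa((t))$.

The function $U$ has degree one, and an element of $G(\PP^1)$ makes it equal to $u$. The value of $x$ at $\infty$ is a $\kappa[[t]]$-point of $V$ reducing to $y$, and an automorphism of $\kappa[[t]]$ makes it equal to $y$. The remaining freedom is exactly the group used in the definition of a branch.

The resulting curve on $\PP$ meets $H$ and $V$ only at points that specialize into $S$. By (2) it has degree $e$. Regularity at $\infty$ shows that its vector $\gamma$, normalized so that $\gamma_0$ is monic, has coefficients in $\kappa[[t]]$. By (1), (3) and the regularity of $\zeta$, it has the required valuations and satisfies (\ref{F}) with $\theta=\psi(y)t^N$. So it is a branch.

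We have identified the branches with the global classes that have the prescribed local behaviour. It remains to apply Lemma 3. Q.E.D.

\subsection{Proof of Proposition 5}

(i) Choose $V^\circ$ disjoint from the centres of the following valuations: those of $\bw'$, the valuations $v_1,\dots,v_l$, and the valuations of $\beta$ at the zeros of $g$ for all orbits of type (a). There are finitely many of these centres, and by Proposition 2 they are proper subvarieties of $V$. So the hypothesis of Lemma 5(ii) holds.

Fix a triple counted by $n(\bw')$. By Lemma 5, the sum of $\mu(O)$ over the orbits with this root is the sum of the expressions (\ref{product}) over all $\bar\varphi$. To choose $\bar\varphi$ is to choose integers $\ord_s\bar\varphi$, $s\in S\setminus\{\infty\}$, with sum $-q$. By (\ref{data}), the result depends only on the valuation at $0$ and on the list of valuations $w_s$ at the other points of $S\setminus\{\infty\}$. By Lemma 2(iii), these depend only on $\bw'$.

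\medskip
(ii) Let $\beta$ be a solution of $\bw$. By Proposition 4, every branch with this root is a morphism to $W_J$, and the points $s_i$ specialize to distinct points with the valuations $w_i$. This determines $\bar\varphi$ and all the types. We show that it also determines the local classes.

Let $s\in S\setminus\{\infty\}$ and $w_s=m\ord_T$. If $s=\bar s_i$, put $E=E_i$ and $j=j_i$. Otherwise $m=1$ and $T$ is not exceptional. In that case put $j=0$, and let $E$ be any divisor transversal to $Y_J$ at the generic point of $T$. Let $\varepsilon$ and $\sigma$ be local equations of $E$ and $Y_J$ at that point.

On a branch, $\varepsilon$ has order $m$ on the closed fibre and vanishes to order $m$ along a section. So $\varepsilon=z^m$, where $z\in\hat\OO_s[[t]]$ reduces to a uniformizer. The pull-back of $V$ to $W_J$ has the local equation $\sigma\varepsilon^{b(E)}$. Hence, by (\ref{F}), $\sigma/(\tau z^j)$ is a unit. Consider the elements
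$$
z,\qquad\frac{\sigma}{\tau z^j},\qquad U\ \ (U/z\mbox{ if }s=0),
$$
together with $M-2$ functions restricting to a transcendence basis of $\CC(T)$. By Lemma 4(i) they reduce to coordinates at $s$. By Remark 2 the local class is unique.

Conversely, make these elements independent of $t$. The functions $\varepsilon$, $\sigma$ and the chosen $M-2$ functions are \'etale coordinates on $W_J$ at the generic point of $T$. So we get a deformation which is a morphism to $W_J$. If $s=\bar s_i$, then away from $t=0$ it meets the preimage of $V$ only along $z=0$, with the valuation $v_i$. For the other points $s$ it does not meet the preimage of $V$ away from $t=0$. In both cases $d_s=w_s(H)$, and these numbers add up to $e$. By the bijection in the proof of Lemma 5, the local classes patch to exactly one branch. Thus $\mu(\bw)=1$.

\medskip
(iii) By Proposition 2 and Lemma 5, the orbits of type (b) contribute the sum of the products
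$$
n_\lambda(e',\Sigma_\lambda)\,n_0(e-e',\Sigma_0)
$$
in which $\alpha=(e';\Sigma_\lambda)$ is a tail. Here we use the pair of kind (b) with $k=k_\alpha$. At $\lambda$, the data (\ref{data}) are the trivial valuation, $-k_\alpha$ and $0$, and the definition of the type does not involve $v_0$. So
$$
n(\alpha):=n_\lambda(e',\Sigma_\lambda)
$$
depends only on $\alpha$. If $\bv$ is a lift, the centre of $v_0$ is not $V$, and so $e'<e$ by Proposition 2.

Let $\bv=\bv(\alpha)$ and $e'=e$. Then $g(0)\neq0$, so all of $s_1,\dots,s_l$ specialize to $\lambda$. The tail is therefore $\alpha$, and the type at $0$ is $(0,\emptyset)$. This type means that the functions $x_j/x_0$ and $U$ are regular and that $\varphi/U^{k_\alpha-q}$ is a unit. The elements $U$, $\varphi/U^{k_\alpha-q}$ and a transcendence basis of $\CC(V)$ reduce to coordinates at $0$. Just as at $\infty$, there is exactly one such local class.

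So $n(\alpha)$ occurs with coefficient $1$. In particular it is finite, being at most $\sum\mu(O)$. For the same reason, in any ambient system the coefficient of a non-zero $n(\alpha)$ is finite.

This completes the proof of Proposition 5, and with it the proofs of Proposition 1 and of the theorem. Q.E.D.

\section*{References}

{\parindent=0pt\parskip=6pt

[BBPZ] B\"ohning C., Graf von Bothmer H.-C., Pirutka A. and Zhang Z., Stable irrationality of quartic hypersurfaces, arXiv:2611.15702.

[dF1] de Fernex T., Birationally rigid hypersurfaces. Invent. Math. {\bf 192} (2013), 533--566; erratum, {\bf 203} (2016), 675--680.

[dF2] de Fernex T., Birational rigidity of singular Fano hypersurfaces, arXiv:1208.6073.

[EP] Eckl T. and Pukhlikov A.V., On the locus of non-rigid hypersurfaces, arXiv:1210.3715.

[Fi] Fiammengo E., Hypersurfaces that are far from ruled, arXiv:2611.22972.

[G] Gathmann A., Absolute and relative Gromov--Witten invariants of very ample hypersurfaces. Duke Math. J. {\bf 115} (2002), 171--203.

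[Gr] Grothendieck A., Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2), Expos\'es XI and XII. North-Holland, 1968.

[Hi] Hironaka H., Resolution of singularities of an algebraic variety over a field of characteristic zero. Ann. of Math. {\bf 79} (1964), 109--326.

[Ho] Horikawa E., On deformations of holomorphic maps I. J. Math. Soc. Japan {\bf 25} (1973), 372--396.

[Ht] Hotchkiss J., The rationality problem for hypersurfaces of degree at least five, arXiv:2610.10509.

[IM] Iskovskikh V.A. and Manin Yu.I., Three-dimensional quartics and counterexamples to the L\"uroth problem. Math. USSR Sb. {\bf 15} (1971), 141--166.

[K] Koll\'ar J., Nonrational hypersurfaces. J. Amer. Math. Soc. {\bf 8} (1995), 241--249.

[LZ] Liu Y. and Zhuang Z., Birational superrigidity and K-stability of singular Fano complete intersections, arXiv:1803.08871.

[Me] Mella M., Birational geometry of quartic 3-folds II: the importance of being ${\bf Q}$-factorial. Math. Ann. {\bf 330} (2004), 107--126.

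[MP] Mella M. and Polastri E., Equivalent birational embeddings, arXiv:0906.4858.

[O] Oka M., Non-degenerate complete intersection singularity. Hermann, 1997.

[P1] Pukhlikov A.V., Birational automorphisms of Fano hypersurfaces. Invent. Math. {\bf 134} (1998), 401--426.

[P2] Pukhlikov A.V., Birationally rigid Fano hypersurfaces with isolated singularities, arXiv:math/0106110.

[P3] Pukhlikov A.V., Birational geometry of Fano hypersurfaces of index two, arXiv:1310.2572.

[P4] Pukhlikov A.V., Birational geometry of singular Fano hypersurfaces of index two, arXiv:1712.08796.

[S] Schreieder S., Stably irrational hypersurfaces of small slopes. J. Amer. Math. Soc. {\bf 32} (2019), 1171--1199.

[T] Totaro B., Hypersurfaces that are not stably rational. J. Amer. Math. Soc. {\bf 29} (2016), 883--891.

[Va] Vakil R., The enumerative geometry of rational and elliptic curves in projective space. J. reine angew. Math. {\bf 529} (2000), 101--153.

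}
\end{document}
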